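\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Sharp Ramsey bounds for colorings of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $r_d(k;m)$ be the least $n$ such that every $m$-coloring of the edges of $K_n$ with dual VC-dimension at most $d$ contains a monochromatic $K_k$. Fox, Pach, and Suk proved that $r_d(k;m)\le 2^{c(k,d)m}$. We show that $r_d(k;m)\le\binom{k+d}{d}^{cm}$ for an absolute constant $c$. Up to the value of $c$, this is tight for all $k\ge d$ and all $m$. It also yields $r_d(3;m)=\min\{d,m\}^{\Theta(m)}$. For two colors, it follows that every $n$-vertex graph of VC-dimension at most $d$ has a clique or an independent set of size $n^{\Omega(1/d)}$. This exponent has the optimal order; the best previous one was $d^{-O(d)}$.
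\end{abstract}

\section{Introduction}

Among any $n$ segments in the plane, one can find $n^{1/5}$ that are pairwise intersecting or pairwise disjoint~\cite{LMPT}. Ramsey's theorem, applied to their intersection graph, yields only about $\log n$ such segments, and for general graphs nothing more is true. Alon \emph{et al.}~\cite{APPRS} proved that a polynomial bound holds for all semi-algebraic graphs of bounded complexity. It has since become clear that improvements of this kind often need no geometry, only a bound on the Vapnik-Chervonenkis dimension. The \emph{VC-dimension} of a set system $\F$ is the largest size of a set $S$ all of whose subsets have the form $F\cap S$ with $F\in\F$. The VC-dimension of a graph is that of its system of neighborhoods. In this paper we study exactly how much is gained in Ramsey's theorem by bounding this parameter.
\smallskip

For $k\ge3$ and $m\ge2$, let $r(k;m)$ be the least $n$ for which every $m$-coloring of the edges of $K_n$ has a monochromatic $K_k$. Schur~\cite{Schur} proved that $r(3;m)=O(m!)$, and the argument of Erd\H os and Szekeres~\cite{ES} gives $r(k;m)\le m^{km}$. Erd\H os conjectured that $r(3;m)$ grows only exponentially. This was recently disproved by OpenAI~\cite{OAI}: there is an absolute constant $c'>0$ such that
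\begin{equation}\label{oai}
r(3;m)>m^{c'm}\qquad\text{for all } m\ge2.
\end{equation}

The picture is different for colorings of bounded dimension. The \emph{dual VC-dimension} of $\F$ is the largest number of members of $\F$ whose Venn diagram has no empty cell. Given a coloring of the edges of the complete graph on $V$ with colors $1,\ldots,m$, let $N_q(v)$ be the set of vertices joined to $v$ in color $q$. The dual VC-dimension of the coloring is that of $\F=\{N_q(v):v\in V,\ q\in[m]\}$. For $d\ge2$, define $r_d(k;m)$ in the same way as $r(k;m)$, but admitting only colorings of dual VC-dimension at most $d$. Extending their work on semi-algebraic colorings~\cite{FPSsa}, Fox, Pach, and Suk~\cite{FPS} proved that
$$r_d(k;m)\le 2^{c(k,d)m}.$$
Their argument does not give a bound polynomial in $k$, even for $m=2$. Such a bound amounts to the Erd\H os-Hajnal conjecture~\cite{EH} for graphs of bounded VC-dimension. After a near-polynomial estimate in~\cite{FPSEH}, this was settled by Nguyen, Scott, and Seymour~\cite{NSS}: every $n$-vertex graph of VC-dimension at most $d$ has a clique or an independent set of size $n^{\eta_d}$, where $\eta_d\ge 2^{-2^{O(d)}}$. Sun, Wang, and Zeng~\cite{SWZ} improved this to $\eta_d\ge(Cd)^{-d}$ for a constant $C$. Their bound for $m$ colors, $k^{(Cd)^{d(m-1)}}$, is polynomial in $k$ but doubly exponential in $m$. Our main result strengthens all of these estimates for $r_d(k;m)$ at once.

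\begin{theorem}\label{main}
There is an absolute constant $c$ such that for all $k\ge3$, $d\ge2$, and $m\ge2$,
$$r_d(k;m)\le\binom{k+d}{d}^{cm}.$$
In particular, $r_d(k;m)\le k^{cdm}$ and $r_d(k;m)\le d^{ckm}$, after adjusting $c$.
\end{theorem}

Together with suitable constructions, this determines the order of $\log r_d(k;m)$ in the following two ranges.

\begin{theorem}\label{sharp}
Let $k\ge3$, $d\ge2$, and $m\ge2$.
\begin{enumerate}
\item[(a)] If $k\ge d$, then $r_d(k;m)=(2k/d)^{\Theta(dm)}$, where the implied constants are absolute.
\item[(b)] We have $r_d(k;m)=\min\{d,m\}^{\Theta(m)}$, where the implied constants depend only on $k$.
\end{enumerate}
\end{theorem}

We do not determine the order when $k$, $d/k$, and $m$ all tend to infinity. As we show in Section~\ref{remarks}, tightness in that range is equivalent to the statement $r(k;m)=m^{\Theta(km)}$ about ordinary Ramsey numbers. For two colors, we obtain the order of the Erd\H os-Hajnal exponent.

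\begin{corollary}\label{eh}
There is an absolute constant $\eta>0$ such that every $n$-vertex graph of VC-dimension at most $d$, where $d\ge1$, has a clique or an independent set of size at least $n^{\eta/d}$. This is best possible apart from the value of $\eta$.
\end{corollary}

The usual partition results make a graph of VC-dimension $d$ homogeneous up to an error $\eps$ at the price of $\eps^{-O(d)}$ parts. Suppose that a clique is assembled in $T$ steps, each taking place inside a part produced by the previous one. Then the error must be exponentially small in $T$, and paying for this at every step costs $2^{O(dT^2)}$ parts. Our main tool is a partition lemma in which the payment is postponed. The error of a step decreases geometrically with its age, and the total price is only $2^{O(dT)}$. The proof is a weighted count of shattered families, which takes the place of the induction on the dimension in~\cite{NSS,SWZ}. Weighted counts of shattered sets were used in learning theory by Alon, Hanneke, Holzman, and Moran~\cite{AHHM}.

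The partition lemma is proved in Section~\ref{sec2}. In Section~\ref{sec3} we develop an idea from~\cite{FPS}: a large part that sees many colors has a smaller clique number in each of them. Theorem~\ref{main} is proved in Section~\ref{sec4}, and the lower bounds in Section~\ref{sec5}.
\smallskip

Logarithms are in base 2. In Sections~\ref{sec2}--\ref{sec4}, all implied constants are absolute, and we make no attempt to optimize them.

\section{A partition lemma}\label{sec2}

Let $\F$ be a set system on a finite set $V$, with dual VC-dimension at most $d$. Families of members of $\F$ may contain repetitions. A set $F$ \emph{crosses} $A\subset V$ if it contains some, but not all, points of $A$. The \emph{atoms} of a family $\G$ are the nonempty cells of its Venn diagram. We say that $A$ \emph{shatters} a family $\cS$ if $A$ meets $2^{|\cS|}$ atoms of $\cS$. Thus a shattered family has at most $d$ members, and every nonempty set shatters the empty family.

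We need two standard facts. The first is Pajor's form~\cite{Pajor} of the Sauer-Shelah lemma.

\begin{lemma}\label{pajor}
Let $\G\subset\F$ and $A\subset V$. The number of atoms of $\G$ that meet $A$ is at most the number of subfamilies of $\G$ shattered by $A$. In particular, $\G$ has at most $(e+e|\G|/d)^d$ atoms.
\end{lemma}

By Lemma~\ref{pajor}, the sets $\{F\in\G:F\text{ crosses }\{u,v\}\}$, for $u,v\in V$, form a set system of VC-dimension $O(d)$ on $\G$. The $\eps$-net theorem~\cite{HW,BEHW} provides a set of size $O(d\eps^{-1}\log\eps^{-1})$ that meets all of them of size greater than $\eps|\G|$. This gives the second fact.

\begin{lemma}\label{net}
There is an absolute constant $c_0\ge1$ such that for every $\G\subset\F$ and $0<\eps\le1/2$, there is $\N\subset\G$ with $|\N|\le c_0d/\eps^2$ for which any pair of points in the same atom of $\N$ is crossed by at most $\eps|\G|$ members of $\G$.
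\end{lemma}

Let $\phi$ be a positive function on the nonempty subsets of $V$ such that $\phi(B)\le\phi(A)$ whenever $B\subset A$. Put $\rho(A)=|A|/\phi(A)$, and call $A$ \emph{critical} if $\rho(B)\le\rho(A)$ for all nonempty $B\subset A$. By maximizing $\rho$, we see that every nonempty set $A$ has a critical subset $B$ with $\rho(B)\ge\rho(A)$. On a first reading of the next lemma, one may take $\phi\equiv1$. Then every set is critical, and (ii) says that a typical point lies in a part of size at least $\lambda^{-O(dT)}|V|$.

\begin{lemma}\label{partition}
Let $\lambda\ge60$ and $T\ge1$, and suppose that $V$ is critical. For every critical set $A$ and every integer $\ell\ge1$, let $\N(A,\ell)\subset\F$ be a family of size at most $d\lambda^\ell$. Then there are partitions $\PP_0=\{V\},\PP_1,\ldots,\PP_T$ of $V$ into critical sets, each refining the previous one, such that
\begin{enumerate}
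\item[(i)] if $s<t$, $A\in\PP_s$, $B\in\PP_t$, and $B\subset A$, then no member of $\N(A,t-s)$ crosses $B$;
\item[(ii)] $\displaystyle\sum_{B\in\PP_T}\frac{|B|}{|V|}\,\rho(B)^{-1/2}\le\lambda^{dT}\rho(V)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\PP_0,\ldots,\PP_t$ have been defined. Let $B\in\PP_t$, and for $s\le t$ let $A_s$ be the part of $\PP_s$ containing $B$. The \emph{pending family} of $B$ is the disjoint union of the families $\N(A_s,u-s)$ over $0\le s\le t<u\le T$. A member of $\N(A_s,u-s)$ has \emph{deadline} $u$ and \emph{weight} $(2\lambda)^{t-u}$. The weight of a subfamily is the product of the weights of its members. Let $Z_t(B)\ge1$ be the total weight of the subfamilies of the pending family that are shattered by $B$.

The members with $s=t$ are called \emph{new}. Their weights add up to at most $\sum_{\ell\ge1}d\lambda^\ell(2\lambda)^{-\ell}=d$. Hence the total weight of all families of new members is at most $e^d$. In particular, $Z_0(V)\le e^d$.

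If $t<T$, we refine each $B\in\PP_t$ in two steps.

\smallskip
\noindent\emph{Step 1.} Multiply the weight of every pending member by $2\lambda$. Since shattered families have at most $d$ members, their total weight becomes at most $(2\lambda)^dZ_t(B)$. Let $\D$ consist of the members with deadline $t+1$, which now have weight $1$, and let $\mathcal W$ consist of the other pending members. Cut $B$ into pieces along the atoms of $\D$. This ensures (i). For a piece $D$, let $Y(D)$ be the total weight of the subfamilies of $\mathcal W$ shattered by $D$. We claim that
\begin{equation}\label{cut}
\sum_D Y(D)\le(2\lambda)^dZ_t(B).
\end{equation}
Indeed, fix $\cS\subset\mathcal W$, and let $U$ be the union of the pieces that shatter $\cS$. By Lemma~\ref{pajor}, the number of these pieces is at most the number of families $\cS'\subset\D$ shattered by $U$. For each such $\cS'$, the set $B$ shatters $\cS\cup\cS'$, and this family has the same weight as $\cS$. Summing over $\cS$ gives (\ref{cut}).

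\smallskip
\noindent\emph{Step 2.} Partition each piece $D$ into critical sets $B_1,B_2,\ldots$ greedily. That is, put $U_1=D$, choose a critical set $B_i\subset U_i$ with $\rho(B_i)\ge\rho(U_i)$, and put $U_{i+1}=U_i\setminus B_i$. The sets $B_i$ are the parts of $\PP_{t+1}$. As $\rho(B_i)\ge|U_i|/\phi(D)$, we have
$$\sum_i\sqrt{|B_i|\phi(B_i)}\le\sqrt{\phi(D)}\sum_i\frac{|U_i|-|U_{i+1}|}{\sqrt{|U_i|}}\le2\sqrt{|D|\phi(B)}.$$
A pending family shattered by $B_i$ consists of a subfamily of $\mathcal W$ shattered by $D$ and some new members. Therefore $Z_{t+1}(B_i)\le e^dY(D)$.

\smallskip
By (\ref{cut}) and the Cauchy-Schwarz inequality,
$$\sum_{B'\in\PP_{t+1},\,B'\subset B}\sqrt{|B'|\phi(B')Z_{t+1}(B')}\le2e^{d/2}\sqrt{\phi(B)}\sum_D\sqrt{|D|Y(D)}\le2(2e\lambda)^{d/2}\sqrt{|B|\phi(B)Z_t(B)}.$$
Iterating, and using $Z_T\ge1$ and $8e^2<\lambda$, we obtain
$$\sum_{B\in\PP_T}\sqrt{|B|\phi(B)}\le e^{d/2}\big(2(2e\lambda)^{d/2}\big)^T\sqrt{|V|\phi(V)}\le\lambda^{dT}\sqrt{|V|\phi(V)}.$$
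This is (ii).
\end{proof}

\section{Stars in critical sets}\label{sec3}

Fix an $m$-coloring of the complete graph on $V$ with dual VC-dimension at most $d$. A \emph{$q$-clique} is a set all of whose edges have color $q$. Let $\omega_q(A)$ be the size of the largest $q$-clique in $A$, so that $\omega_q(A)\ge1$ for nonempty $A$. From now on,
$$\phi(A)=\prod_{q=1}^m b(\omega_q(A))^C,\qquad\text{where}\qquad b(\omega)=\binom{\omega+d-1}{d}$$
and $C\ge31$ is an absolute constant chosen below. Note that $b(\omega+1)/b(\omega)=1+d/\omega$, that $b(\omega)\le\omega^d$, and that $\rho(A)=1$ if $|A|=1$. If $A$ is critical, then
\begin{equation}\label{crit}
\phi(A)/\phi(B)\le|A|/|B|\qquad\text{for all nonempty }B\subset A.
\end{equation}

The next lemma says that a critical set has many stars whose edges have distinct colors, and that these colors have large clique numbers.

\begin{lemma}\label{stars}
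If $C$ is sufficiently large, then for every critical set $A$ with $|A|\ge2$, there are an integer $p\ge1$, a set of colors $Q$, and a set $X\subset A$ such that, with $R=(32p)^6$,
\begin{enumerate}
\item[(i)] $|Q|\le R$ and $|X|\ge|A|/R$;
\item[(ii)] for every $x\in X$, there are $p$ colors $q\in Q$ with $|N_q(x)\cap A|\ge|A|/R$;
\item[(iii)] $\omega_q(A)>d\sqrt p$ for every $q\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density of a color is the fraction of ordered pairs in $A\times A$ that form an edge of that color. The densities add up to at least $1/2$, and $\sum j^{-3/2}<3$. Hence, for some $j\ge1$, there is a set $Q_0$ of $j$ colors of density at least $\gamma=j^{-3/2}/6$ each. For $q\in Q_0$, let
$$X_q=\{x\in A:|N_q(x)\cap A|\ge\gamma|A|/4\}.$$
At most $\gamma|A|^2/2$ ordered pairs of color $q$ have an end outside $X_q$. Thus $|X_q|\ge\sqrt{\gamma/2}\,|A|\ge j^{-3/4}|A|/4$. By averaging, at least $j^{-3/4}|A|/8$ vertices belong to at least $j^{1/4}/8$ of the sets $X_q$.

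Put $p=\lceil j^{1/4}/16\rceil$ and $R=(32p)^6$. Then $|Q_0|\le R$, and there are at least $2|A|/R$ vertices $x\in A$ that have $2p-1$ colors $q\in Q_0$ with $|N_q(x)\cap A|\ge|A|/R$. Call $q$ \emph{light} if $\omega_q(A)\le d\sqrt p$, and \emph{heavy} otherwise. Each of these vertices has $p$ light colors or $p$ heavy colors among its $2p-1$. So (i) and (ii) hold for some $X$, where $Q$ is either the set of light colors or the set of heavy colors of $Q_0$. It remains to exclude the first possibility.

Suppose that all colors in $Q$ are light. Apply Lemma~\ref{net} to $\G=\{N_q(v):v\in A,\ q\in Q\}$ with $\eps=1/(4R^2)$. By Lemma~\ref{pajor}, there is a set $B\subset X$ with $|B|\ge R^{-O(d)}|A|$ in which every pair is crossed by at most $|A|/(4R)$ members of $\G$. Fix $u\in B$, and let $q_1,\ldots,q_p$ be its colors from (ii). Let
$$W_i=\{v\in N_{q_i}(u)\cap A:|N_{q_i}(v)\cap B|\ge|B|/2\}.$$
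If $v\in(N_{q_i}(u)\cap A)\setminus W_i$, then $N_{q_i}(v)$ crosses $\{u,u'\}$ for more than half of the vertices $u'\in B$. There are at most $|A|/(2R)$ such $v$, so $|W_i|\ge|A|/(2R)$.

Since $W_i\subset N_{q_i}(u)$, we have $\omega_{q_i}(W_i)<\omega_{q_i}(A)$. Now (\ref{crit}) gives
$$1+\frac d{\omega_{q_i}(W_i)}\le(2R)^{1/C}\le2p^{1/4}.$$
Hence $W_i$ contains a $q_i$-clique $I_i$ of size exactly $a=\lceil d/(2p^{1/4})\rceil\le d$.

Consider the $pa$ sets $N_{q_i}(v)$ with $i\in[p]$ and $v\in I_i$. Each contains at least half of $B$, so at least a third of the vertices of $B$ belong to at least $pa/4$ of them. These sets have at most $(e+ep)^d$ atoms. Thus some $B'\subset B$ with $|B'|\ge R^{-O(d)}|A|$ is contained in at least $pa/4$ of them. Every $q_i$-clique in $B'$ can be extended by all $v\in I_i$ with $B'\subset N_{q_i}(v)$. Therefore
$$\sum_{i=1}^p\big(\omega_{q_i}(A)-\omega_{q_i}(B')\big)\ge pa/4\ge dp^{3/4}/8.$$
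For $\omega\le d\sqrt p$, we have $b(\omega+1)/b(\omega)\ge1+1/\sqrt p\ge2^{1/\sqrt p}$. By (\ref{crit}), it follows that
$$2^{Cdp^{1/4}/8}\le\phi(A)/\phi(B')\le R^{O(d)},$$
where the implied constant does not depend on $C$. As $\log R=O(p^{1/4})$, this is a contradiction when $C$ is large enough.
\end{proof}

We fix such a $C$ for the rest of the paper.

\section{Proof of Theorem \ref{main}}\label{sec4}

Theorem~\ref{main} is the first inequality of the following result. The second inequality allows different clique sizes in different colors.

\begin{theorem}\label{gen}
There is an absolute constant $c$ with the following property. Consider an $m$-coloring of the complete graph on an $n$-element set $V$ with dual VC-dimension at most $d$, and let $\omega=\max_q\omega_q(V)$. Then
$$n\le\binom{\omega+d}{d}^{cm}\qquad\text{and}\qquad n\le\big(\omega_1(V)\cdots\omega_m(V)\big)^{cd}.$$
\end{theorem}

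We prove it by applying the next lemma repeatedly.

\begin{lemma}\label{round}
There is an absolute constant $c_1$ with the following property. Let $L\ge2$, and let $V$ be critical, with $|V|\ge2$ and $\omega_q(V)\le Ld$ for all $q$. Put
$$\psi(A)=\prod_{q=1}^m\max\{\omega_q(A),d/L\}.$$
Then there is a nonempty set $B\subset V$ with $\rho(B)\ge L^{-c_1d}\rho(V)$ such that $|B|=1$ or $\psi(B)\le\psi(V)/L$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{gen}, assuming Lemma~\ref{round}]
Let $V_0\subset V$ be critical with $\rho(V_0)\ge n/\phi(V)$. As long as $|V_i|\ge2$, apply Lemma~\ref{round} to the coloring induced on $V_i$, with a parameter $L_i$ specified below. Let $V_{i+1}$ be a critical subset of the resulting set $B$ with $\rho(V_{i+1})\ge\rho(B)$. The process ends with a one-element set $V_t$. Since $\rho(V_t)=1$,
\begin{equation}\label{iter}
n\le\phi(V)(L_0\cdots L_{t-1})^{c_1d}.
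\end{equation}
By Lemma~\ref{stars}(iii), we have $\max_q\omega_q(V_i)>d$ for every $i<t$.

For the first inequality, take $L_i=L=1+\omega/d$, which is at least $2$ if $t>0$. The function $\psi$ takes values between $(d/L)^m$ and $(dL)^m$, so $t\le2m+1$. Now use (\ref{iter}) together with $L^d\le\binom{\omega+d}{d}$ and $\phi(V)\le\binom{\omega+d}{d}^{Cm}$.

For the second inequality, take $L_i=\max_q\omega_q(V_i)$. Then $d/L_i<1$, so $\psi(A)=\prod_q\omega_q(A)$. In either outcome of Lemma~\ref{round}, this product drops by a factor of at least $L_i$. Hence $L_0\cdots L_{t-1}\le\prod_q\omega_q(V)$. Now use (\ref{iter}) together with $\phi(V)\le\prod_q\omega_q(V)^{Cd}$.
\end{proof}

The rest of this section is devoted to the proof of Lemma~\ref{round}. We build a tree of nested stars whose leaves carry large sets of vertices. We then choose cliques in these sets and combine them along the tree.

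\medskip
\noindent\textbf{The partitions.}
For every critical set $A\subset V$ with $|A|\ge2$, fix $p,Q,X,R$ as in Lemma~\ref{stars}, and for each $x\in X$ fix a list of $p$ colors as in part (ii) of that lemma. Put $h=h(A)=\lceil\log R\rceil$, and let
$$T_0=\lceil86\log(2L)\rceil,\qquad T=12T_0.$$
By Lemma~\ref{stars}(iii), $p<L^2$. Since $30\le h\le31+6\log p$, we have
\begin{equation}\label{hbounds}
h\le T_0,\qquad h\le43\log(1+\sqrt p),\qquad\max\{R,|Q|,p+1\}\le2^h.
\end{equation}

For $\ell\ge h$, let $\N(A,\ell)$ be given by Lemma~\ref{net}, applied to $\{N_q(v):v\in A,\ q\in Q\}$ with $\eps=2^{-31\ell}$. In all other cases, let $\N(A,\ell)$ be empty. Let $\PP_0,\ldots,\PP_T$ be the partitions given by Lemma~\ref{partition} with $\lambda=2^{62}c_0$.

The \emph{$q$-density} of a pair of sets $(B,B')$ is the fraction of pairs $(x,y)\in B\times B'$ with $y\in N_q(x)$. The two sets need not be disjoint. For a given color $q$, let $\beta_t(x,y)$ be the $q$-density of the pair of parts of $\PP_t$ containing $x$ and $y$.

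\begin{observation}\label{homog}
Let $A\in\PP_s$ with $|A|\ge2$, let $q\in Q$, and let $s+h\le t\le T$. If $(x,y)$ is chosen uniformly from $A\times A$, then $\E[\beta_t(1-\beta_t)]\le2^{-30(t-s)}$.
\end{observation}

\begin{proof}
Put $\ell=t-s$. Choose $x'$ and $y'$ independently and uniformly from the parts of $\PP_t$ containing $x$ and $y$, respectively. By Lemma~\ref{partition}(i), the number of $v\in A$ for which $N_q(v)$ crosses $\{x,x'\}$ is at most $2^{-31\ell}|Q||A|\le2^{-30\ell}|A|$. So $N_q(y)$ crosses $\{x,x'\}$ with probability at most $2^{-30\ell}$. Likewise, $N_q(x')$ crosses $\{y,y'\}$ with probability at most $2^{-30\ell}$. Hence exactly one of $xy$ and $x'y'$ is an edge of color $q$ with probability at most $2\cdot2^{-30\ell}$. This probability equals $2\E[\beta_t(1-\beta_t)]$.
\end{proof}

\noindent\textbf{The tree.}
A \emph{label} is a pair $(A,s)$ with $s<2T_0$ and $A\in\PP_s$. We call $s$ its \emph{time}. The label is \emph{active} if $s<T_0$ and $|A|\ge2$. We define a \emph{tree} with root labeled $(A,s)$ recursively.
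\begin{itemize}
\item If $(A,s)$ is not active, the tree is a single leaf. It carries a \emph{block}, which is a part of $\PP_T$ contained in $A$.
\item If $(A,s)$ is active, let $p,Q,h$ be the parameters of $A$. The root $z$ carries distinct colors $q_1,\ldots,q_p\in Q$ and has children $z_0,z_1,\ldots,z_p$. Each $z_i$ is the root of a tree and has a label $(A_i,s+h)$ with $A_i\subset A$.
\end{itemize}
Different nodes may have the same label or the same block. Since $p+1\le2^h$, a tree has at most $2^{2T_0}$ leaves.

An active node $z$ as above is \emph{pure} if, for every $i\in[p]$, every block $B$ below $z_0$, and every block $B'$ below $z_i$, the $q_i$-density of $(B,B')$ is at least $1-2^{-(T-s)}$. It is \emph{overshadowed} if it has a proper descendant with an active label $(A',s')$ such that $h(A')\ge2(s'-s)$. A tree is \emph{good} if each of its active nodes is pure or overshadowed. Informally, a node may fail to be pure if a very large star occurs soon after it, and in that case the large star will make up for the loss.

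Given a label $(A,s)$, a time $t$ with $s\le t\le T$, and a part $B\in\PP_t$ inside $A$, define a sequence as follows. Start with $s_0=s$. As long as $s_j<t$ and $(A^j,s_j)$ is active, where $A^j$ is the part of $\PP_{s_j}$ containing $B$, put $s_{j+1}=s_j+h(A^j)$. Let $\theta(B,t)<2T_0$ be the last term. If a tree with root $(A,s)$ has a block inside $B$, then every $(A^j,s_j)$ with $s_j\le t$ is the label of a node on the path to that block.

\begin{observation}\label{tree}
For every label $(A,s)$, there is a random good tree with root $(A,s)$ such that, whenever $s\le t\le T$ and $B\in\PP_t$ lies inside $A$,
\begin{equation}\label{spread}
\Pr[\text{some block is contained in }B]\le8^{\theta(B,t)-s}\,\frac{|B|}{|A|}.
\end{equation}
\end{observation}

\begin{proof}
We use downward induction on $s$. If $(A,s)$ is not active, take as the block the part of $\PP_T$ containing a uniformly random vertex of $A$.

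Suppose that $(A,s)$ is active. Choose $x_0\in X$ uniformly, and let $q_1,\ldots,q_p$ be its list of colors. Then choose $x_i\in N_{q_i}(x_0)\cap A$ uniformly and independently for $i\in[p]$. The vertex $x_0$ takes each value with probability at most $R/|A|$, and so does each $x_i$ given $x_0$. For $0\le i\le p$, let $A_i$ be the part of $\PP_{s+h}$ containing $x_i$. Attach to the root independent random good trees with roots $(A_i,s+h)$, as provided by the induction hypothesis.

We claim that the root is pure or overshadowed with probability at least $1/2$. Suppose it is neither. Then there are $q=q_i$ and two blocks, below $z_0$ and $z_i$, that violate purity. Let $t\ge s+h$ be the least time at which the parts $B,B'\in\PP_t$ containing these blocks have $q$-density less than $1-2^{-(t-s)}$. Put $\ell=t-s$.

\smallskip
\noindent\emph{Case 1: $\ell=h$.} Then $x_0x_i$ has color $q$ and $1-\beta_t(x_0,x_i)>2^{-h}$. By Observation~\ref{homog}, the fraction of pairs in $A\times A$ with these two properties is
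$$\E\big[\beta_t\,\mathbf 1_{\{1-\beta_t>2^{-h}\}}\big]\le2^{-29h}.$$
Summing over $q\in Q$, this case has probability at most $|Q|R^22^{-29h}\le2^{-26h}$.

\smallskip
\noindent\emph{Case 2: $\ell>h$.} On $B\times B'$, we have $\beta_{t-1}\ge1/2$ and $1-\beta_t>2^{-\ell}$. The average of $\beta_t$ over a pair of parts of $\PP_{t-1}$ is $\beta_{t-1}$. So, by Observation~\ref{homog}, the fraction of pairs in $A\times A$ satisfying both inequalities is at most
$$2^\ell\,\E\big[(1-\beta_t)\mathbf 1_{\{\beta_{t-1}\ge1/2\}}\big]\le2^{\ell+1}\E[\beta_{t-1}(1-\beta_{t-1})]\le2^{31-29\ell}.$$

We also have $\theta(B,t)\le s+3\ell$. Indeed, if $\theta(B,t)>t$, then $\theta(B,t)=s_j+h(A^j)$ for some $j\ge1$ with $s_j<t$. Since the root is not overshadowed, $h(A^j)<2(s_j-s)<2\ell$. The same applies to $B'$.

Fix $q$ and a pair $B,B'\in\PP_t$ with $\theta(B,t),\theta(B',t)\le s+3\ell$. The values of $\theta$ are unchanged if they are computed from the labels at time $s+h$ containing $B$ and $B'$. By (\ref{spread}) for the subtrees and by their independence, the probability that $q=q_i$ for some $i$, that $B$ contains a block below $z_0$, and that $B'$ contains a block below $z_i$, is at most $R^28^{6\ell}|B||B'|/|A|^2$. Summing over the relevant pairs $(B,B')$ and over $q\in Q$, this case has probability at most $2^{3h+18\ell+31-29\ell}\le2^{31-8\ell}$ for a given $\ell$.

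\smallskip
As $h\ge30$, these probabilities add up to less than $1/2$, which proves the claim. We now condition on the root being pure or overshadowed. The resulting tree is good, and every probability has at most doubled.

It remains to check (\ref{spread}), which is trivial for $t=s$. If $s<t\le s+h$, then $\theta(B,t)=s+h$, and $B$ contains a block only if it contains some $x_i$. This has probability at most $2(p+1)R|B|/|A|\le8^h|B|/|A|$. If $t>s+h$, let $A'$ be the part of $\PP_{s+h}$ containing $B$. By induction, the probability in question is at most
$$2(p+1)R\,\frac{|A'|}{|A|}\cdot8^{\theta(B,t)-s-h}\frac{|B|}{|A'|}\le8^{\theta(B,t)-s}\frac{|B|}{|A|}.\qedhere$$
\end{proof}

Apply Observation~\ref{tree} to $(V,0)$. By (\ref{spread}) and Lemma~\ref{partition}(ii), the expected sum of $\rho(B)^{-1/2}$ over the distinct blocks $B$ is at most $8^{2T_0}\lambda^{dT}\rho(V)^{-1/2}$. Since $T=O(\log L)$, we can fix a good tree in which every block satisfies
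\begin{equation}\label{big}
\rho(B)\ge L^{-O(d)}\rho(V).
\end{equation}
If some leaf has time less than $T_0$, then its block has one element and we are done. So we assume that all leaves have time at least $T_0$.

\medskip
\noindent\textbf{The cliques.}
Number the leaves $1,\ldots,N$, where $N\le2^{2T_0}$, and let $B_1,\ldots,B_N$ be their blocks. Define an edge-colored graph $H$ on $[N]$ as follows. For every pure node $z$ and each of its colors $q_i$, join all leaves below $z_0$ to all leaves below $z_i$ in color $q_i$. Write $\pi(ij)$ for the color of an edge $ij$ of $H$. The $\pi(ij)$-density of $(B_i,B_j)$ is at least $1-\delta$, where $\delta=2^{-11T_0}$.

Let $Q^*$ be the set of colors used in $H$. The sum of $p$ over all active nodes is $N-1$, so $|Q^*|\le N$. By Lemma~\ref{stars}(iii), $\omega_q(V)>d$ for every $q\in Q^*$. The next step, which is in the spirit of Erd\H os and Szemer\'edi~\cite{ESz}, turns dense pairs into complete ones.

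\begin{observation}\label{cliques}
There are sets $B_j'\subset B_j$ with $|B_j'|\ge L^{-O(d)}|B_j|$, and $q$-cliques $I_{q,j}\subset B_j'$ for $q\in Q^*$ and $j\in[N]$, such that
$$|I_{q,j}|\ge\omega_q(B_j')-\frac d{2NL},$$
and $I_{q,i}$ is completely joined to $I_{q,j}$ in color $q$ whenever $\pi(ij)=q$.
\end{observation}

\begin{proof}
Call $v\in B_i$ \emph{typical for $i$} if $|B_j\setminus N_{\pi(ij)}(v)|\le2N\delta|B_j|$ for every edge $ij$ of $H$. By Markov's inequality, at least half of $B_i$ is typical for $i$. For $j=1,\ldots,N$ in turn, we choose a set $B_j'\subset B_j$ of vertices typical for $j$, and then a maximum $q$-clique $J_{q,j}\subset B_j'$ for each $q\in Q^*$.

To choose $B_j'$, let $\G_j$ be the family of sets $N_{\pi(ij)}(v)$, where $i<j$ is a neighbor of $j$ in $H$ and $v\in J_{\pi(ij),i}$. Then $|\G_j|\le NLd$, and each member misses at most $2N\delta|B_j|$ vertices of $B_j$. Hence at least a quarter of the vertices of $B_j$ are typical for $j$ and lie outside at most $8N^2Ld\delta$ members of $\G_j$. Let $B_j'$ be a largest set of such vertices within one atom of $\G_j$. By Lemma~\ref{pajor}, there are at most $(e+eNL)^d=L^{O(d)}$ atoms, so $B_j'$ is large enough.

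Finally, for every $j$ and every member $N_q(v)$ of $\G_j$ that does not contain $B_j'$, delete $v$ from the clique $J_{q,i}$ that gave rise to this member. The total number of deletions is at most $8N^3Ld\delta\le d/(2NL)$, because $16N^4L^2\le2^{11T_0}$. Let $I_{q,j}$ be what remains of $J_{q,j}$.
\end{proof}

By (\ref{big}) and the monotonicity of $\phi$, we have $\rho(B_j')\ge L^{-O(d)}\rho(V)$ for all $j$. It therefore suffices to find $j$ with $\psi(B_j')\le\psi(V)/L$. If $\omega_q(B_j')<d/L$ for some $j$ and some $q\in Q^*$, then this $j$ works, as $\omega_q(V)>d$. So we may assume that, for all $j$ and all $q\in Q^*$,
\begin{equation}\label{loss}
\omega_q(B_j')\ge d/L\qquad\text{and hence}\qquad|I_{q,j}|\ge\Big(1-\frac1{2N}\Big)\omega_q(B_j')>0.
\end{equation}

For a node $z$ and $q\in Q^*$, let $\Omega_q(z)$ be the size of the largest $q$-clique in the union of the sets $I_{q,j}$ over the leaves $j$ below $z$. Put $\Pi(z)=\prod_{q\in Q^*}\Omega_q(z)$. These quantities do not decrease as we move towards the root.

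\begin{observation}\label{gain}
If $z$ is pure, with children $z_0,\ldots,z_p$, then $\Pi(z)\ge(1+\sqrt p)\min_i\Pi(z_i)$.
\end{observation}

\begin{proof}
Let $g=\Pi(z)/\min_i\Pi(z_i)$. For $i\in[p]$, we have $\Omega_{q_i}(z_i)/\Omega_{q_i}(z)\ge\Pi(z_i)/\Pi(z)\ge1/g$. Observation~\ref{cliques} gives $\Omega_{q_i}(z)\ge\Omega_{q_i}(z_0)+\Omega_{q_i}(z_i)$, so $\Omega_{q_i}(z_0)\le(1-1/g)\Omega_{q_i}(z)$. The colors $q_i$ are distinct, and hence
$$1/g\le\Pi(z_0)/\Pi(z)\le(1-1/g)^p.$$
Thus $g>1$ and $g\ge(1+\frac1{g-1})^p\ge1+\frac p{g-1}$, that is, $g\ge1+\sqrt p$.
\end{proof}

Let $j$ be a leaf minimizing $\Pi(j)$. We claim that every node $z$ with label $(A,s)$ satisfies
$$86\log\frac{\Pi(z)}{\Pi(j)}\ge\begin{cases}T_0-s&\text{if $z$ is a leaf,}\\ T_0-s+h(A)&\text{if $z$ is active.}\end{cases}$$
This holds for leaves, since they have $s\ge T_0$. Let $z$ be active, put $h=h(A)$, and assume the claim for all proper descendants of $z$. If $z$ is pure, then by Observation~\ref{gain} and (\ref{hbounds}), the left-hand side is at least $2h+(T_0-s-h)$, as required. Otherwise $z$ is overshadowed by a descendant with label $(A',s')$. Then $s'\ge s+h$, and the left-hand side is at least
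$$T_0-s'+h(A')\ge T_0-s'+2(s'-s)\ge T_0-s+h.$$

Applying the claim to the root, and using (\ref{loss}) and $|Q^*|\le N$, we obtain
$$\prod_{q\in Q^*}\omega_q(V)\ge2^{T_0/86}\,\Pi(j)\ge2L\Big(1-\frac1{2N}\Big)^N\prod_{q\in Q^*}\omega_q(B_j')\ge L\prod_{q\in Q^*}\omega_q(B_j').$$
By the first part of (\ref{loss}), this gives $\psi(B_j')\le\psi(V)/L$. This completes the proof of Lemma~\ref{round}, and with it the proof of Theorem~\ref{main}.\qed

\section{Proofs of Theorem \ref{sharp} and Corollary \ref{eh}}\label{sec5}

The lower bounds come from the classical product construction (see Abbott~\cite{Ab}), which barely increases the dual VC-dimension.

\begin{lemma}\label{product}
Let $1\le m_0\le m$. If there is an $m_0$-coloring of $K_{n_0}$ with dual VC-dimension at most $d-1$ and no monochromatic $K_k$, then $r_d(k;m)>n_0^{\lfloor m/m_0\rfloor}$.
\end{lemma}

\begin{proof}
Let $\chi$ be the given coloring, and let $t=\lfloor m/m_0\rfloor$. Give a pair $u,v\in[n_0]^t$ the color $(i,\chi(u_iv_i))$, where $i$ is the first coordinate in which $u$ and $v$ differ. There is no monochromatic $K_k$. The neighborhood of $v$ in color $(i,q)$ consists of all $u$ that have the prefix $(v_1,\ldots,v_{i-1})$ and satisfy $u_i\in N_q(v_i)$. Two neighborhoods with different prefixes are disjoint or nested, so all members of a shattered family have the same prefix. Any one member shatters the remaining ones, which therefore project to a shattered family of $\chi$. Hence the family has at most $d$ members.
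\end{proof}

A monochromatic $K_{k-1}$ has dual VC-dimension at most $1$, so for all $d\ge2$,
\begin{equation}\label{basic}
r_d(k;m)>(k-1)^m.
\end{equation}
Next, let $m_0=\min\{m,\lfloor\sqrt{d/k}\rfloor\}$ and suppose that $m_0\ge2$. Any coloring on $r(k;m_0)-1\le m_0^{km_0}$ vertices has dual VC-dimension at most $km_0\log m_0\le d-1$. Hence
\begin{equation}\label{transfer}
r_d(k;m)>\big(r(k;m_0)-1\big)^{\lfloor m/m_0\rfloor}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sharp}]
(a) For $k\ge d$, we have $\binom{k+d}{d}\le(2ek/d)^d\le(2k/d)^{3d}$, so the upper bound follows from Theorem~\ref{main}. If $d$ is bounded, the lower bound follows from (\ref{basic}). Assume then that $d$ is large, and put
$$\gamma=\tfrac12\sqrt{d/k},\qquad n_0=\lfloor\gamma^{-d/20}\rfloor\ge(2k/d)^{d/40},\qquad s=\lfloor d/4\rfloor.$$
Consider the random graph on $n_0$ vertices with edge probability $\gamma$. The expected number of copies of $K_{s,s}$ is at most $(n_0^2\gamma^s)^s$. The expected number of independent sets of size $k$ is at most $(n_0e^{-\gamma(k-1)/2})^k$. Since $\gamma\le1/2$, $\ln n_0\le d/(20\gamma)$, and $\gamma k=d/(4\gamma)$, both quantities are less than $1/2$ for large $d$. So there is a graph $G$ on $n_0$ vertices with neither configuration. As $k\ge2s$, it has no $K_k$.

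Color the edges and the non-edges of $G$ with two colors, and suppose that $d$ sets $N_{q_i}(v_i)$ are shattered. They are distinct and pairwise intersecting, so the vertices $v_i$ are distinct. By prescribing membership in the first $s$ sets, we find at least $2^{d-s}-s\ge s$ common neighbors of $v_1,\ldots,v_s$ in $G$, a contradiction. Thus the coloring has dual VC-dimension at most $d-1$. Lemma~\ref{product} now gives $r_d(k;m)>n_0^{\lfloor m/2\rfloor}$.

(b) The upper bound follows from Theorem~\ref{main} and $r(k;m)\le m^{km}$. It suffices to prove the lower bound for $k=3$. If $\min\{d,m\}$ is bounded, use (\ref{basic}). Otherwise $m_0\ge\min\{d,m\}^{1/3}$, and (\ref{transfer}) together with (\ref{oai}) gives $r_d(3;m)\ge m_0^{\Omega(m)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{eh}]
Let $G$ have VC-dimension at most $d$, and color its edges and non-edges with two colors. Suppose that $d+2$ sets $N_{q_i}(v_i)$ are shattered. As above, the vertices $v_i$ are distinct. The other vertices of $G$ then have at least $2^{d+2}-(d+2)$ different neighborhoods in $\{v_1,\ldots,v_{d+2}\}$. The Sauer-Shelah lemma allows only $\sum_{i\le d}\binom{d+2}{i}=2^{d+2}-(d+3)$. So the coloring has dual VC-dimension at most $d+1$, and Theorem~\ref{gen} gives
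$$n\le(\alpha(G)\omega(G))^{c(d+1)},$$
where $\alpha(G)$ and $\omega(G)$ are the independence number and the clique number. This proves the first assertion.

For the second, let $d$ be large and $k\ge d^2$, and take the graph from the proof of Theorem~\ref{sharp}(a). Since adjacency is symmetric, its VC-dimension is at most $d$. It has at least $k^{d/80}$ vertices and no clique or independent set of size $k$.
\end{proof}

\section{Concluding remarks}\label{remarks}

For $3\le k\le d$, our results and the bound $r(k;m)\le m^{km}$ give
$$2^{\Omega(km)}\le r_d(k;m)\le\min\{2d/k,m\}^{O(km)},$$
where the lower bound comes from $r_d(k;m)\ge r_k(k;m)$. These estimates match when $d/k$ or $m$ is bounded, and the upper bound is tight for bounded $k$ by Theorem~\ref{sharp}(b). If $r(k;m)=m^{\Theta(km)}$ uniformly in $k$ and $m$, then (\ref{transfer}) shows that the upper bound is always tight. The converse follows by taking $d\ge km$. So the remaining case is equivalent to a problem about unrestricted colorings, which to our knowledge is open.

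One may also assume only that each color class, as a graph, has VC-dimension at most $d$. A shattered family then contains at most $d$ neighborhoods of each color, so the coloring has dual VC-dimension at most $dm$. By Theorem~\ref{main}, if there is no monochromatic $K_k$, then the number of vertices is at most $k^{O(dm^2)}$. This improves the bound of~\cite{SWZ} for such colorings, but we do not know whether the exponent can be made linear in $m$.

\begin{problem}
Fix $d$. Suppose that an $m$-coloring of $K_n$ has no monochromatic triangle, and that each color class has VC-dimension at most $d$. Is it true that $n\le2^{O(m)}$?
\end{problem}

\end{document}
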